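\documentclass[10pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\numberwithin{equation}{section}
\makeatletter\let\c@subsection\c@equation\makeatother
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\Oi}{\Omega^\infty}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\gl}{\operatorname{gl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title[The logarithm of a $T(n)$-local ring spectrum]{The logarithmic
cohomology operation of an arbitrary $T(n)$-local ring spectrum}
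\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a $p$-adically convergent formula, in terms of power operations,
for the logarithm on the units of every $T(n)$-local commutative ring
spectrum, at every prime and every height. This extends Rezk's theorem for
Morava $E$-theory, and is a special case of a formula for the
Bousfield--Kuhn idempotent. We deduce a closed formula at height one and
$p=2$ with no hypothesis on the ring, and a lift of Rezk's Euler factor to
the $T(n)$-local sphere.
\end{abstract}

\maketitle

\section{Introduction}

The $p$-adic logarithm of $x\in 1+p\Z_p$ is the limit of
$(x^{p^k}-1)/p^k$. Thus one obtains it from the function $x-1$ by iterating
the operator which replaces $f(x)$ by $f(x^p)/p$, an operator which fixes
every homomorphism. We show that a similar procedure computes the logarithm
of a commutative ring spectrum. Power operations take the place of the
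$p$th power, and integration over the classifying space of a finite group
takes the place of division by $p$.

\subsection{The logarithm}

Fix a prime $p$ and a height $n\geq1$. Let $L$ be localization with respect
to a $v_n$-telescope $T(n)$. A \textbf{$T(n)$-local ring} will mean a
$T(n)$-local commutative $S$-algebra; every $K(n)$-local commutative
$S$-algebra is one. For such a ring $R$, the functor of Bousfield and Kuhn
\cite{Bou,Kuhn89} gives an equivalence $L\gl_1R\simeq R$. We obtain a map
$\ell\colon\gl_1R\to R$, and so a homomorphism
\[
\ell\colon R^0(K)^\times\to R^0(K)
\]
for each space $K$. When $R$ is $K(n)$-local this is the logarithm
$\ell_{n,p}$ of \cite{Rezk}.

Rezk computed $\ell$ when $R$ is a Morava $E$-theory \cite[1.11]{Rezk}. He
also computed it when $n=1$ and the torsion in $\pi_0LS$ maps to zero in
$\pi_0R$, which is automatic for odd $p$ \cite[1.9]{Rezk}. The
$K(1)$-local sphere at $p=2$ does not satisfy this condition; the logarithm
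on its $\pi_0$ was found by Clausen \cite{Cla} and Carmeli and Yuan
\cite{CY}. For $n\geq2$ I know of no earlier formula which applies to all
$K(n)$-local rings. The difficulty is that Rezk's formula uses operations
attached to subgroups of a formal group. A general ring does not have
these, and $E$-theory does not see the torsion in the homotopy of $LS$.

\subsection{Powers and integrals}

Let $G$ be a finite group and $A(G)$ its Burnside ring. An element
$z\in A(G)$ is determined by its \textbf{marks}, the numbers of points
fixed by the subgroups of $G$. It defines a stable cohomotopy class of
$BG$. So for any spectrum $X$ and $x\in X^0(K)$ we have a product
$z\cdot x\in X^0(BG\times K)$. When $X=\gl_1R$ we write this product
exponentially, as $u^z$. If $z=[T]-[T']$ for finite $G$-sets $T$ and $T'$,
then
\[
u^z=P_T(u)/P_{T'}(u)\in R^0(BG\times K)^\times,
\]
where $P_T$ is the power operation of degree $|T|$, restricted along
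$G\to\Sigma_T$ \cite[\S7]{Rezk}. We write $z\boxtimes z'\in A(G\times G')$
for the external product.

For a $T(n)$-local spectrum $Y$, Kuhn's theorem on Tate cohomology
\cite{Kuhn04} provides a transfer along $BG\to\mathrm{pt}$, written
\[
\int_{BG}\colon Y^0(BG\times K)\to Y^0(K).
\]
We put $c_z=\int_{BG}z\in\pi_0LS$.

\subsection{The logarithm for $T(n)$-local rings}\label{ss-elements}

Write $V_j=C_p^{\,j}$. Define
\[
y=p-[C_p]\in A(C_p),\qquad
e=\sum_{j=0}^n(-1)^jp^{(j-1)(j-2)/2}\sum_{[V_n:H]=p^j}[V_n/H]\in A(V_n).
\]
The element $e$ comes from \cite[\S12]{Rezk}. Its mark is $p$ at $V_n$ and
$0$ at every proper subgroup. Let $G_0=V_n$, and choose a finite
$G_0$-complex $Z_0$ with equivariant Euler characteristic $e$. Let
$G_{i+1}=G_i\wr C_p$ act on $Z_{i+1}=Z_i^{\,p}$, and let $z_i\in A(G_i)$ be
the equivariant Euler characteristic of $Z_i$. Finally put
\[
d=(n-1)(n-2)/2,\qquad \Gamma=G_d\times C_p,\qquad
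\gamma=z_d\boxtimes y\in A(\Gamma).
\]
For $n\leq2$ we have just $\Gamma=V_{n+1}$ and $\gamma=e\boxtimes y$.

\begin{thm}\label{thm-main}
The element $c_\gamma\in\pi_0LS$ is a unit. There is an integer $N\geq1$,
depending only on $p$ and $n$, such that
\[
\ell(u)\equiv c_\gamma^{-k}\int_{B\Gamma^k}
\bigl(u^{\gamma^{\boxtimes k}}-1\bigr)
\mod p^{\lfloor k/N\rfloor}R^0(K)
\]
for every $T(n)$-local ring $R$, every space $K$, every
$u\in R^0(K)^\times$, and every $k\geq1$.
\end{thm}

No division by $p$ occurs here, so the formula applies to rings with
torsion. If one is willing to invert $p$ there is a shorter expression. For
an abelian group $M$, we topologize $M[1/p]$ using the images of the
subgroups $p^jM$.

\begin{thm}\label{thm-rational}
For $R$, $K$ and $u$ as above, the sequence
$p^{-k}\int_{BV_n}\bigl((u^e)^{p^k}-1\bigr)$ converges to $c_e\,\ell(u)$ in
$R^0(K)[1/p]$.
\end{thm}

We may read this as $c_e\,\ell(u)=\int_{BV_n}\log(u^e)$. For Morava
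$E$-theory, the character formula \eqref{eq-character} turns it into the
identity $\ell(u)=\frac1p\log(1+pM(u))$ of \cite[1.11]{Rezk}. That identity
is one of the inputs to our proof.

\subsection{The Bousfield--Kuhn idempotent}

Let $X$ be any spectrum and $Y$ a $T(n)$-local spectrum. The group
$Y^0(\Oi X)$ consists of the unstable operations $f\colon X^0(-)\to
Y^0(-)$. The Bousfield--Kuhn functor defines an idempotent $\varphi$ on
this group, whose image is the group $[X,Y]$ of stable maps. The logarithm
is $\varphi$ applied to the inclusion $GL_1R\to\Oi R$ \cite[\S5]{Rezk}. If
$z\in A(G)$ and $c_z$ is a unit, define an operator $W_z$ on $Y^0(\Oi X)$
by
\[
(W_zf)(x)=c_z^{-1}\int_{BG}\bigl(f(z\cdot x)-f(0)\bigr).
\]

\begin{thm}\label{thm-projector}
Let $z$ be either $y$ or $\gamma$. Then $c_z$ is a unit, and the following
hold.
\begin{enumerate}
\item[(a)] $Y^0(\Oi X)=\ker(1-W_z)\oplus\im(1-W_z)$, and $\varphi$ is the
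projection onto the first summand. In particular $f$ is an infinite loop
map if and only if $W_zf=f$.
\item[(b)] If $F$ is a finite spectrum of type $n$, then the map
$W_z^kf-\varphi f\colon\Sigma^\infty_+\Oi X\to Y$ is null after smashing
with $F$, for all $k$ beyond a bound depending only on $F$.
\item[(c)] There is $N=N(p,n)$ such that $W_\gamma^kf\equiv\varphi f$
modulo $p^{\lfloor k/N\rfloor}$ for all $k\geq1$.
\end{enumerate}
\end{thm}

The groups in question need not be separated, so a limit may fail to
specify an element uniquely. Part (a) removes this ambiguity. It says that
$\ell\colon\gl_1R\to R$ is the unique homotopy class of maps of spectra for
which $\Oi\ell$ differs from the inclusion $GL_1R\to\Oi R$ by an element of
$\im(1-W_y)$. Note that the definition of $W_y$ does not mention $n$.

The class $y$ is, up to sign, the Kahn--Priddy map. Kuhn \cite{Kuhn04} and
Clausen and Mathew \cite{CM} combine theorems of Kahn--Priddy type with the
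Bousfield--Kuhn functor to prove Tate vanishing, that is, to construct the
integral. Theorem \ref{thm-projector} goes in the other direction and
recovers $\varphi$ from the integral. The criterion in (a) is an analogue,
at all heights, of the transfer criterion of Madsen, Snaith and Tornehave
in $K$-theory \cite{MST}.

\subsection{Height one at the prime two}

For $n=1$ and $p=2$ we have $L=L_{K(1)}$ and
$\pi_0LS=\Z_2[\varepsilon]/(2\varepsilon,\varepsilon^2)$. Let $\theta$ be
the usual power operation on $K(1)$-local rings.

\begin{thm}\label{thm-k1}
For every $K(1)$-local commutative $S$-algebra $R$ at $p=2$, every space
$K$, and every $u\in R^0(K)^\times$,
\[
\ell(u)=\sum_{k=1}^\infty(-1)^k\frac{2^{k-1}}{k}
\left(\frac{\theta(u)}{u^2}\right)^k
+\varepsilon\left(\frac{\theta(u)}{u^2}\right)^2.
\]
\end{thm}

The series is the one in \cite[1.9]{Rezk}, where it is assumed that
$\varepsilon$ vanishes in $R$. For $u=r\in\Z_2^\times\subset\pi_0LS$ the
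theorem gives $\frac12\log r+\frac{r-1}2\varepsilon$, in agreement with
\cite{Cla,CY}.

\subsection{The Euler factor}

On a suspension, and hence on the positive homotopy groups of $\gl_1R$, the
logarithm is a finite sum. Put
\[
\alpha_j(x)=\int_{BV_j}P_{V_j}(x),
\]
where $V_j$ acts on itself by translation.

\begin{thm}\label{thm-euler}
There are integers $J$ and $q_0$, depending only on $p$ and $n$, with the
following property. For every $T(n)$-local ring $R$, every based space $K$,
and every $x\in\widetilde R^0(\Sigma^qK)$ with $q\geq1$,
\[
\ell(1+x)=\sum_{j=0}^{J}\frac{\alpha_j(x)}{(1-p)(1-p^2)\cdots(1-p^j)}.
\]
If $q\geq q_0$, the terms with $j>n$ vanish.
\end{thm}

In Morava $E$-theory the $j$th term is $(-1)^jp^{j(j-1)/2}T_{j,p}(x)$ up to
torsion, where $T_{j,p}$ is the Hecke operator of \cite[1.12]{Rezk}. So the
theorem lifts the Euler factor found there to the $T(n)$-local sphere.
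Integrals of power operations were first used to define Hecke operators on
general $K(n)$-local rings by Ganter \cite{Gan}; see \cite{CSY,Myers} for
later work on such operations.

Our proofs give no numerical values for $N$, $J$ or $q_0$. In particular I
do not know whether one can always take $J=n$.

\subsection{Structure of the proof}

Rezk showed that $\varphi$ is the action of an idempotent $v$ in a
commutative ring $\A$. The operator $W_y$ is the action of another element
$w\in\A$ (\S\ref{sec-ring}).

\textit{First part.} In \S\ref{sec-projector} we show that $w-v$ is
topologically nilpotent. By the nilpotence theorem this can be checked in
Morava $E$-theory, where $v$ is known.

\textit{Second part.} Convergence in the $p$-adic topology needs a
different argument, which takes place in $\A$ itself. We use the blueshift
theorem of \cite{BHN} to decompose the integrals rationally
(\S\ref{sec-euler-classes}), find an approximate linear recurrence among
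them, and dispose of torsion by the nilpotence theorem of \cite{MNN}
(\S\ref{sec-padic}).

Theorems \ref{thm-k1} and \ref{thm-euler} follow from a criterion for
recognizing the logarithm (\S\ref{sec-recognition}). They are proved in
\S\ref{sec-k1} and \S\ref{sec-suspension}.

\subsection{Conventions}

We write $L[K]=L\Sigma^\infty_+K$ and $\Lambda=\Z_p^n$. We let $E$ be a
Morava $E$-theory of height $n$, with $\cO=\pi_0E$ and maximal ideal
$\m=(p,u_1,\dots,u_{n-1})$. A $T(n)$-local spectrum is $p$-complete and
$L_n^f$-local, so it is acyclic for $H\F_p$ and for $K(m)$ with $m>n$.
Numbered references to \cite{Rezk} and \cite{BHN} are to the arXiv
versions.

\section{A ring of operators}\label{sec-ring}

\subsection{Integration}

Every map $\pi$ of finite groupoids has a transfer $\pi_!$ in $T(n)$-local
cohomology theories. These transfers are natural in the theory, are
compatible with composites and products, and are the ordinary transfers
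when $\pi$ is a covering \cite{HL,CSY}. The map $\int_{BG}$ is the slant
product with a class $[BG]\in\pi_0L[BG]$, and
$[B(G\times G')]=[BG]\times[BG']$. If $x\in E^0(BG)$ has character $\chi_x$
in the sense of \cite{HKR}, then by \cite{Gan}
\begin{equation}\label{eq-character}
\int_{BG}x=\frac1{|G|}\sum_{f\colon\Lambda\to G}\chi_x(f).
\end{equation}
Since $[C_p]$ is the transfer of $1$ from the trivial group, its integral
is $1$. Hence $c_y=p\int_{BC_p}1-1$. This is a unit, because $LS$ is
$p$-complete. Its image in $\cO$ is $p^n-1$.

\subsection{The logarithmic element}

The \emph{multiplicative} $E_\infty$-structure of $\Oi S$ makes $L[\Oi S]$
a $T(n)$-local ring. Let $\A$ be its $\pi_0$. Products of elements of $\A$
will always refer to this structure, which is denoted $\circ$ in
\cite{Rezk}. Since $\Oi S$ acts on $\Oi X$, the ring $\A$ acts on
$L[\Oi X]$, and so on $Y^0(\Oi X)$ for $T(n)$-local $Y$. Let
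$\epsilon_X\colon L[\Oi X]\to LX$ be the localized counit. For $X=S$ it
gives a ring homomorphism $\tau\colon\A\to\pi_0LS$.

\begin{prop}[Rezk]\label{prop-rezk}
There is a natural section $\lambda_X\colon LX\to L[\Oi X]$ of $\epsilon_X$
such that $\varphi f=f\lambda_X\epsilon_X$. The element $v\in\A$
represented by $\lambda_S$ acts on $L[\Oi X]$ as $\lambda_X\epsilon_X$. It
satisfies $\tau(v)=1$ and $av=\tau(a)v$ for all $a\in\A$.
\end{prop}

This is \cite[4.3, 5.5, 9.3]{Rezk}, in the telescopic form explained in
\cite[3.3]{Rezk}; our $\lambda$ is called $\lambda^+$ there.

\subsection{Elements from Burnside rings}

Regard $z\in A(G)$ as a map $BG\to\Oi S$, and put
\[
\br z=z_*[BG]-0_*[BG]\in\A.
\]
It acts on an operation $f$ by
$(\br zf)(x)=\int_{BG}(f(z\cdot x)-f(0))$. From the definitions,
\begin{equation}\label{eq-bracket}
\br z\br{z'}=\br{z\boxtimes z'},\qquad\tau\br z=c_z.
\end{equation}
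If $c_z$ is a unit we put $w_z=c_z^{-1}\br z$. This element acts as $W_z$,
and $w_zv=v$. Since $v$ is idempotent, we get
\begin{equation}\label{eq-formal}
w_z^k-v=(w_z-v)^k\quad(k\geq1),\qquad
1-w_z=(1-v)\bigl(1-(w_z-v)\bigr).
\end{equation}
We abbreviate $w=w_y$ and $\nu=w-v$.

We also need the \emph{additive} structure. For $q\geq0$ let $R_q$ be the
group ring $L[\Oi S^q]$. By the adjunction between $\Sigma^\infty_+\Oi$ and
$\gl_1$ \cite{ABGHR}, it corepresents the functor $R\mapsto\pi_q\gl_1R$ on
the homotopy category of $T(n)$-local rings. As groups, $\pi_0R_0=\A$. If
$\uu\in\pi_0R_0$ is the universal unit, then
$\br z=\int_{BG}(\uu^z-1)$.

\subsection{Three lemmas}

Let $R$ be a $T(n)$-local ring. Call $a\in\pi_0R$ \textbf{topologically
nilpotent} if, for every finite $F$ of type $n$, the map
$a^k\wedge F\colon F\to R\wedge F$ is null for large $k$. Multiples of such
an element are again topologically nilpotent.

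\begin{lemma}\label{lem-nilpotent}
If some power of $a$ maps into $\m\cdot\pi_0L_{K(n)}(E\wedge R)$, then $a$
is topologically nilpotent. If $a$ is topologically nilpotent, then $1-a$
is a unit.
\end{lemma}
\begin{proof}
The ring spectrum $R\wedge F\wedge DF$ is $K(m)$-acyclic for all $m\neq n$,
$0\leq m\leq\infty$. The given power of $a$ has zero Hurewicz image in
$E/\m$-homology, hence in $K(n)$-homology. By \cite[Theorem 3]{HS}, the
image of $a$ in $\pi_0(R\wedge F\wedge DF)$ is nilpotent. This proves the
first statement. For the second, multiplication by $1-a$ is an equivalence
on $R\wedge F$, and smashing with $F$ detects equivalences of $T(n)$-local
spectra.
\end{proof}

\begin{lemma}\label{lem-torsion}
Every torsion element of $\A$ is nilpotent.
\end{lemma}
\begin{proof}
In an $H_\infty$ ring spectrum, every element of the kernel of the integral
Hurewicz map is nilpotent \cite{MNN}. The integral homology of $L[\Oi S]$
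is rational, so this kernel contains the torsion.
\end{proof}

\begin{lemma}\label{lem-cauchy}
Let $B$ be a commutative ring, and suppose $x-1$ is nilpotent in $B/p$.
Then $p^{-j}(x^{p^j}-1)$ is a Cauchy sequence in $B[1/p]$.
\end{lemma}
\begin{proof}
Choose $C$ with $x^{p^{C+1}}\equiv1$ mod $p$. Then
$x^{p^j}-1\in p^{j-C}B$ for $j>C$. By the binomial theorem, the difference
between the terms of index $j+1$ and $j$ lies in the image of
$p^{j-2C-1}B$ for large $j$.
\end{proof}

If $B$ is torsion free and $p$-complete, we call the limit $\log x$. It
takes products to sums, and is given by the usual series when $x\equiv1$
mod $p$.

\section{The operator $W_y$ and the logarithmic element}
\label{sec-projector}

\begin{prop}\label{prop-nu}
The element $\nu=w-v\in\A$ is topologically nilpotent.
\end{prop}

\subsection{Recollections on Morava $E$-theory}

Let $\cE=\pi_0L_{K(n)}(E\wedge R_0)$, with the ring structure coming from
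$R_0$. Let $D$ be the ring of full level $p$ structures on the formal group
of $E$. It is local, and finite and free over $\cO$. Identify
$\Lambda/p\Lambda$ with $V_n$, and let $I\subset A(V_n)$ be the ideal of
virtual sets of cardinality zero. We use the following results of
\cite{Rezk}.
\begin{enumerate}
\item[(i)] $\cE$ is the $\m$-adic completion of a free $\cO$-module (11.3).
\item[(ii)] The cocharacter map gives a homomorphism
$\omega\colon A(V_n)\to(D\otimes_\cO\cE)^\times$ from the additive group of
the Burnside ring. For $z\in A(G)$ and $f\colon V_n\to G$, the map $z_*$
carries the cocharacter of $f$ to $\omega(f^*z)$ (10.5, 11.6).
\item[(iii)] If $\zeta\in I$, then $\omega(\zeta)\equiv1$ modulo the
maximal ideal of $D$ (10.10, with $V=\Lambda^*[p]$).
\item[(iv)] $\omega(e)\in1+p\cE$, and the image of $v$ in $\cE$ is
$\frac1p\log\omega(e)$ (12.2, 12.3).
\end{enumerate}

\begin{proof}[Proof of \eqref{prop-nu}]
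Let $B=D\otimes_\cO\cE/(u_1,\dots,u_{n-1})$. By (i), $B$ is torsion free
and $p$-complete, and $\cE/\m\to B/p$ is injective. By \eqref{eq-formal}
and \eqref{lem-nilpotent}, it is enough to show that the image of $w^k$ in
$B$ converges $p$-adically to the image of $v$.

The maximal ideal of $D/\m D$ is nilpotent. So by (iii), $\omega(\zeta)-1$
is nilpotent in $B/p$ for $\zeta\in I$. Therefore
$\zeta\mapsto\log\omega(\zeta)$ extends to a $\Q_p$-linear map
\[
\Log\colon I\otimes\Q_p\to B[1/p],
\]
which is continuous because its source has finite dimension. By (iv), the
image of $v$ is $\Log(e/p)$.

For a homomorphism $f$ from a finite group to $C_p$ write $y_f=f^*y$. Its
marks are $0$ or $p$, so $y_f^2=py_f$. By \eqref{eq-character},
\eqref{eq-bracket} and (ii), the image of $w^k$ in $B[1/p]$ is
\[
(p^n-1)^{-k}\sum_{f_1,\dots,f_k\colon V_n\to C_p}
p^{-k}\bigl(\omega(y_{f_1}\cdots y_{f_k})-1\bigr).
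\]
Let $\Xi$ be the set $\{f_1,\dots,f_k\}$ and put
$y_\Xi=\prod_{f\in\Xi}y_f$. Then
$y_{f_1}\cdots y_{f_k}=p^{k-|\Xi|}y_\Xi$. There are finitely many
possibilities for $\Xi$. So each summand differs from
$\Log(p^{-k}y_{f_1}\cdots y_{f_k})$ by an error which tends to $0$
uniformly as $k\to\infty$. The neighborhoods of $0$ are subgroups, so the
image of $w^k$ differs from
\[
\Log(\eta^k),\qquad\text{where}\quad
\eta=\frac1{p(p^n-1)}\sum_{f\colon V_n\to C_p}y_f,
\]
by a sequence tending to $0$. At a subgroup of index $p^i$, the mark of
$\eta$ is $(p^n-p^i)/(p^n-1)$. This is $1$ if $i=0$, and is divisible by
$p$ otherwise. Hence $\eta^k\to e/p$, as required.
\end{proof}

In particular $1-\nu$ is a unit. By \eqref{eq-formal}, $1-w$ is a unit
multiple of the idempotent $1-v$. Thus in any $\A$-module,
\begin{equation}\label{eq-fixed}
w\phi=\phi\quad\text{if and only if}\quad v\phi=\phi.
\end{equation}

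\section{Euler classes}\label{sec-euler-classes}

The arguments of this section use the method of Euler classes from
\cite{MNN2}. Let $H$ be a finite $p$-group. By its \textbf{rank} we mean
the largest $j$ such that $V_j$ is a quotient of a subgroup of $H$. The
rank does not increase on passing to subgroups or quotients. For a real
representation $\sigma$ of $H$, let
\[
a_\sigma\in\pi_0(LS\wedge S^\sigma)^{hH}
\]
be the class of the inclusion $S^0\to S^\sigma$. We write $\bar\rho_H$ for
the reduced regular representation.

\begin{lemma}\label{lem-euler}
\mbox{}
\begin{enumerate}
\item[(a)] There is $q_0\geq1$ such that $a_{q_0\bar\rho_{V_{n+1}}}=0$.
\item[(b)] If $H$ has rank at least $n$, there is a representation $\sigma$
with $\sigma^H=0$ such that $a_\sigma$ is divisible by $p^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorem 1.5]{BHN}, the geometric $V_j$-fixed points of the Borel
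theory of $L_n^fS$ become zero after smashing with any finite $p$-local
spectrum of type at least $n+1-j$. There is a ring map $L_n^fS\to LS$, so
the same holds for the corresponding spectrum for $LS$, namely
\[
\operatorname*{colim}_m\,(LS\wedge S^{m\bar\rho_{V_j}})^{hV_j}.
\]
For $j=n+1$ this spectrum is zero, which gives (a). For $j=n$ we find that
$p$ acts invertibly on it, so $a_{m\bar\rho_{V_n}}$ is divisible by $p$ for
some $m$.

For (b), choose a subgroup $H'\subseteq H$ and a surjection $H'\to V_n$.
Pulling back gives a representation $\sigma'$ of $H'$ with no nonzero fixed
vector and an equation $a_{\sigma'}=pb$. Apply the multiplicative norm
$\mathrm N$ from $H'$ to $H$, which exists because $LS$ is a commutative
$S$-algebra. We get $a_{\Ind\sigma'}=\mathrm N(p)\,\mathrm N(b)$. Here
$\mathrm N(p)$ is the class of the $H$-set of functions
$H/H'\to\{1,\dots,p\}$, which has exactly $p$ fixed points. The class
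$a_{\bar\rho_H}$ restricts to zero on proper subgroups, so it annihilates
every nontrivial orbit. Thus
\[
a_{\bar\rho_H\oplus\Ind\sigma'}=p\,a_{\bar\rho_H}\mathrm N(b).
\]
Take $\sigma$ to be two copies of $\bar\rho_H\oplus\Ind\sigma'$.
\end{proof}

Let $\delta_H\in A(H)[1/p]$ be the idempotent whose mark is $1$ at $H$ and
$0$ at proper subgroups.

\begin{prop}\label{prop-support}
Let $R$ be a $T(n)$-local ring and $H$ a finite $p$-group.
\begin{enumerate}
\item[(a)] If $H$ cannot be generated by $n$ elements, then $\delta_H$ maps
to $0$ in $R^0(BH)[1/p]$.
\item[(b)] If $x\in R^0(BH)$ restricts to $0$ on every subgroup of rank
less than $n$, then $x$ is nilpotent in $R^0(BH)/p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M$ be $R$ or $R\wedge S/p$. Suppose that $\sigma^H=0$ and that
multiplication by $a_\sigma$ is zero in Borel $M$-cohomology. The Gysin
sequence shows that $M^*(BH)$ injects into $M^*(S(\sigma)_{hH})$. The unit
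sphere $S(\sigma)$ is a finite $H$-complex with proper isotropy groups.
Hence an element of $R^0(BH)$ which acts nilpotently on $M^*(BH')$ for all
proper subgroups $H'$ also acts nilpotently on $M^*(BH)$.

For (a), first take $H=V_{n+1}$ and $M=R$. By \eqref{lem-euler}(a), the
element $|H|\delta_H\in A(H)$ becomes nilpotent in $R^0(BH)$. So the
idempotent $\delta_H$ vanishes in $R^0(BH)[1/p]$. A general $H$ as in (a)
surjects onto $V_{n+1}$, and $\delta_H$ is a multiple of the pullback of
$\delta_{V_{n+1}}$.

For (b), take $M=R\wedge S/p$, which is annihilated by $p^2$. We show by
induction on $|H|$ that $x$ acts nilpotently on $M^*(BH)$. If $H$ has rank
less than $n$, then $x=0$. Otherwise use \eqref{lem-euler}(b) and the first
paragraph. Since $R^0(BH)/p$ embeds in $M^0(BH)$, the result follows.
\end{proof}

For a finite $p$-group $\Pi$, comparison of marks gives
$1=\sum_{H\subseteq\Pi}[\Pi:H]^{-1}\tr_H^\Pi(\delta_H)$ in $A(\Pi)[1/p]$.
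Multiply by $x\in R^0(B\Pi)$ and integrate. We obtain the following
identities in $\pi_0R[1/p]$:
\begin{equation}\label{eq-decompose}
\int_{B\Pi}x=\sum_{H\subseteq\Pi}\frac{|H|}{|\Pi|}\int_{BH}\delta_H\,x|_H
=\frac1{|\Pi|}\sum_{[H]}\frac{|H|}{|\Aut H|}
\sum_{f\colon H\hookrightarrow\Pi}\int_{BH}\delta_H\,f^*x.
\end{equation}
In the last expression $[H]$ runs over isomorphism classes of groups and
$f$ over injective homomorphisms. By \eqref{prop-support}(a), only groups
which can be generated by $n$ elements contribute.

\section{Convergence in the $p$-adic topology}\label{sec-padic}

\subsection{The element $z_d$}

We need an element of a Burnside ring which vanishes on subgroups of small
rank and has invertible integral. The element $e$ has the first property,
but has the second only for $n\leq2$. The wreath products in
\S\ref{ss-elements} repair this. The idea of lowering the valuation of an
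integral by a wreath product is taken from \cite{CSY}.

\begin{lemma}\label{lem-z}
The element $z_d$ restricts to $0$ on every subgroup of $G_d$ of rank less
than $n$, and $c_{z_d}$ is a unit.
\end{lemma}
\begin{proof}
Let $H\subseteq G_i\wr C_p$. If $H\subseteq G_i^{\,p}$, then
$(Z_i^{\,p})^H=\prod_jZ_i^{\mathrm{pr}_jH}$. Otherwise $H$ permutes the
factors transitively, and
$(Z_i^{\,p})^H\cong Z_i^{\mathrm{pr}_1(H\cap G_i^p)}$. In both cases the
subgroups of $G_i$ which occur are subquotients of $H$. By induction,
$\chi(Z_i^H)=0$ whenever $H$ has rank less than $n$. This proves the first
claim, and also shows that $z_i$ is independent of the choice of $Z_0$.

By \eqref{eq-character}, the image of $c_{z_i}$ in $\cO$ is
\[
m_i=\frac1{|G_i|}\sum_{f\colon\Lambda\to G_i}\chi(Z_i^{f(\Lambda)}).
\]
We have $m_0=p^{1-n}|GL_n(\F_p)|$, an integer of $p$-adic valuation $d$. To
compute $m_{i+1}$, sort the homomorphisms $f\colon\Lambda\to G_i\wr C_p$ by
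their projections to $C_p$. Those with trivial projection contribute
$m_i^p/p$. Fix a nontrivial projection, with kernel
$\Lambda'\cong\Lambda$. On its lifts, the assignment
$f\mapsto\mathrm{pr}_1f|_{\Lambda'}$ is a $|G_i|^{p-1}$-to-one map onto
$\Hom(\Lambda',G_i)$, by Shapiro's lemma. So these lifts contribute
$m_i/p$. Therefore
\[
m_{i+1}=\frac{m_i^p+(p^n-1)m_i}{p}.
\]
As long as $p$ divides $m_i$, the valuation drops by exactly one at each
step. Hence $m_d$ is an integer prime to $p$. Now apply
\eqref{lem-nilpotent} to $1-c_{z_d}/m_d\in\pi_0LS$.
\end{proof}

It follows that $c_\gamma=c_{z_d}c_y$ is a unit, and that
\begin{equation}\label{eq-gamma}
w_\gamma-v=w_{z_d}w-w_{z_d}v=w_{z_d}\,\nu.
\end{equation}

\subsection{An approximate recurrence}

The next proposition is the main step.

\begin{prop}\label{prop-padic}
The element $w_\gamma-v$ is nilpotent in $\A/p$.
\end{prop}
\begin{proof}
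Write $G=G_d$ and $z=z_d$. Consider the elements
\[
b_k=\br z\br y^k
=\int_{B(G\times V_k)}\bigl(\uu^{z\boxtimes y^{\boxtimes k}}-1\bigr)\in\A,
\qquad k\geq p^n.
\]
Apply \eqref{eq-decompose} with $R=R_0$ and $\Pi=G\times V_k$. A subgroup
of $\Pi$ generated by $n$ elements has order at most $p^n|G|$. So the
groups $H$ which contribute belong to a finite list independent of $k$.

A homomorphism $H\to\Pi$ is a tuple $(g,f_1,\dots,f_k)$. Put
$\Xi=\{f_1,\dots,f_k\}\subseteq\Hom(H,C_p)$, so that $1\leq|\Xi|\leq p^n$.
Whether the homomorphism is injective depends only on $g$ and $\Xi$. It
pulls $z\boxtimes y^{\boxtimes k}$ back to $p^{k-|\Xi|}(g^*z)y_\Xi$, where
again $y_\Xi=\prod_{f\in\Xi}y_f$. The number of tuples with given $g$ and
$\Xi$ is $s(k,|\Xi|)$, where
\[
s(k,m)=\sum_{i=1}^m(-1)^{m-i}\binom mi\,i^k
\]
counts the surjections from a set of size $k$ to one of size $m$. Thus in
$\A[1/p]$ we have
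\[
b_k=\sum_{t=(H,g,\Xi)}s(k,|\Xi|)\,\beta_{t,k},
\]
a sum over a finite set independent of $k$, where
\[
\beta_{t,k}=\frac{|H|}{|G|\,|\Aut H|}\int_{BH}\delta_H\,
\frac{x_t^{\,p^{k-|\Xi|}}-1}{p^k},
\qquad x_t=\uu^{(g^*z)y_\Xi}\in (R_0)^0(BH).
\]
By \eqref{lem-z}, $x_t-1$ restricts to zero on the subgroups of $H$ of rank
less than $n$. By \eqref{prop-support}(b) and \eqref{lem-cauchy}, each
sequence $(\beta_{t,k})_k$ is Cauchy in $\A[1/p]$.

Let $Q(T)=\prod_{i=1}^{p^n}(T-i)=\sum_rQ_rT^r$. Then
$\sum_rQ_r\,s(k+r,m)=0$ for $m\leq p^n$. Hence
\[
Q(\br y)\br y^k\br z=\sum_rQ_rb_{k+r}
=\sum_t\sum_rQ_r\,s(k+r,|\Xi|)\,(\beta_{t,k+r}-\beta_{t,k}).
\]
The coefficients are integers, so this tends to $0$ in $\A[1/p]$. For some
$k$, therefore, the left side is the sum of an element of $p\A$ and a
torsion element. By \eqref{lem-torsion}, it vanishes in the quotient
$\bar\A$ of $\A/p$ by its nilradical.

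Multiply by the idempotent $1-v$. Since $(1-v)\br y=c_y\nu$, we get
\[
(c_y\nu)^k\,\br z\prod_{i=1}^{p^n}(c_y\nu-i)=0\quad\text{in }\bar\A.
\]
If $p\nmid i$, then $c_y\nu-i$ is a unit, by \eqref{prop-nu} and
\eqref{lem-nilpotent}. If $p\mid i$, it equals $c_y\nu$ in $\bar\A$. So
$\nu^{k'}w_z=0$ in $\bar\A$ for some $k'$. As $\bar\A$ is reduced,
$\nu w_z=0$ in $\bar\A$. By \eqref{eq-gamma} this is the assertion.
\end{proof}

\subsection{Proofs of the main theorems}

We can now assemble the pieces.

\begin{proof}[Proof of \eqref{thm-projector} and \eqref{thm-main}]
We have seen that $c_y$ and $c_\gamma$ are units. For $z=y$ or $\gamma$,
the element $w_z-v$ is topologically nilpotent, by \eqref{prop-nu} and
\eqref{eq-gamma}. By \eqref{eq-formal} and \eqref{lem-nilpotent}, $1-w_z$
is a unit multiple of $1-v$. Since $v$ acts as $\varphi$, this proves (a).
The equation $w_z^k-v=(w_z-v)^k$ proves (b).

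By \eqref{prop-padic} there is $N$ with $(w_\gamma-v)^N\in p\A$. Then
$w_\gamma^k-v\in p^{\lfloor k/N\rfloor}\A$, which proves (c). Finally,
$w_\gamma^k=c_\gamma^{-k}\br{\gamma^{\boxtimes k}}$ by \eqref{eq-bracket}.
So \eqref{thm-main} is the case of (c) in which $f$ is the inclusion
$GL_1R\to\Oi R$.
\end{proof}

\begin{proof}[Proof of \eqref{thm-rational}]
Put $\xi_k=p^{-k}\br{p^ke}$. We must show that $\xi_k\to c_ev$ in
$\A[1/p]$. Since $\uu^e-1$ vanishes on the proper subgroups of $V_n$, the
sequence $\xi_k$ is Cauchy, by \eqref{prop-support}(b) and
\eqref{lem-cauchy}.

Apply \eqref{eq-decompose} to $\br{p^ke\boxtimes y}$. A subgroup of
$V_n\times C_p$ contributes only if it has rank at most $n$ and surjects
onto both factors. These subgroups are the graphs of the $p^n-1$ nontrivial
homomorphisms $f\colon V_n\to C_p$. For each of them, $ey_f=pe$. The factor
$\delta_{V_n}$ can be omitted, as the integrand vanishes on proper
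subgroups. We find
\[
\br y\,\xi_k=(p^n-1)\,\xi_{k+1}.
\]
Hence $(\br y-(p^n-1))\xi_k\to0$. Multiplying by $1-v$ gives
$(c_y\nu-(p^n-1))(1-v)\xi_k\to0$. The first factor is a unit of $\A$, so
$\xi_k-v\xi_k\to0$. But $v\xi_k=\tau(\xi_k)v=c_ev$.
\end{proof}

\section{Recognizing the logarithm}\label{sec-recognition}

If $x\in\pi_q\gl_1R$, we regard $y\cdot x$ as an element of
$\pi_q\gl_1(R^{BC_p})$. Let $LS\oplus LS^q$ be the trivial square-zero
extension, and let $\iota\in\pi_qLS^q$ be the canonical class.

\begin{prop}\label{prop-recognition}
Fix $q\geq0$. Let $\cL\colon\pi_q\gl_1R\to\pi_qR$ be a family of functions,
natural in the $T(n)$-local ring $R$. Suppose that
\begin{enumerate}
\item[(a)] $\cL$ takes the neutral element to $0$;
\item[(b)] $\cL(y\cdot x)=y\,\cL(x)$ in $\pi_qR^{BC_p}$, for all $R$ and
$x$;
\item[(c)] $\cL(1+\iota)=\iota$ for $R=LS\oplus LS^q$.
\end{enumerate}
Then $\cL$ is the map induced by $\ell$.
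\end{prop}
\begin{proof}
The family $\cL$ is determined by its value $\phi\in\pi_qR_q$ on the
universal element $x_q\in\pi_q\gl_1R_q$. By \eqref{prop-rezk} and the
naturality of $\lambda$, the corresponding value of $\ell$ is
$\lambda_{S^q}(\iota)$.

For $z\in A(C_p)$, the ring map $R_q\to R_q^{BC_p}$ classifying
$z\cdot x_q$ is adjoint to the map induced by
\[
BC_p\times\Oi S^q\xrightarrow{z\times1}\Oi S\times\Oi S^q\to\Oi S^q.
\]
Taking $z=y$ and $z=0$, and using (a) and (b), we get
\[
\br y\phi=\int_{BC_p}\bigl(\cL(y\cdot x_q)-\cL(0\cdot x_q)\bigr)=c_y\phi.
\]
So $w\phi=\phi$. By \eqref{eq-fixed},
$\phi=v\phi=\lambda_{S^q}\epsilon_{S^q}(\phi)$.

For a trivial square-zero extension $LS\oplus M$, the map
$\Oi M\to GL_1(LS\oplus M)$ given by $m\mapsto1+m$ is an infinite loop map.
Hence the ring map $R_q\to LS\oplus LS^q$ classifying $1+\iota$ has second
component $\epsilon_{S^q}$. By (c), $\epsilon_{S^q}(\phi)=\iota$, and so
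$\phi=\lambda_{S^q}(\iota)$.
\end{proof}

To check (c) we will use the following remark. The power operations $P_T$
with $|T|>1$ vanish on the classes coming from $M$ in a trivial square-zero
extension, because the extended powers $M^{\wedge m}_{h\Sigma_m}$ map
trivially to $LS\oplus M$ for $m>1$.

\section{The logarithm at height one and the prime two}\label{sec-k1}

In this section $n=1$ and $p=2$. Write $t=[C_2]=2-y$, so that $y^2=2y$ and
$ty=0$. We use two known facts. First, $R^0(BC_2\times K)$ is free over
$R^0(K)$ on $1$ and $y$, and $\theta$ is defined by
\[
P_{C_2}(x)=x^2+\theta(x)\,y;
\]
see \cite{Hop}. The sum and product formulas for $P_{C_2}$ give
$\theta(1)=0$ and
\begin{align*}
\theta(x+x')&=\theta(x)+\theta(x')-xx',\\
\theta(xx')&=x^2\theta(x')+x'^2\theta(x)+2\theta(x)\theta(x').
\end{align*}
Second, $b=\int_{BC_2}1$ equals $1+\varepsilon$ \cite[Theorem A]{CY}. In
particular $c_y=2b-1=1$.

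\begin{lemma}\label{lem-theta}
We have $\theta(y)=-by$. For $s\in\pi_0R$ we have
$\theta(1+sy)=-(s+bs^2)y$ in $R^0(BC_2)$.
\end{lemma}
\begin{proof}
On $B(C_2\times C_2)$, let $y_1$, $y_2$ and $y_{12}$ be the pullbacks of
$y$ along the two projections and the sum map. Restriction to the two
factors shows that $y_{12}=y_1+y_2+\kappa y_1y_2$ for some
$\kappa\in\pi_0LS$. Integrating over $B(C_2\times C_2)$ gives
$b=2b+\kappa$. So $\kappa=-b$.

The class $P_{C_2}(t)$ is that of the set $C_2\times C_2$, on which the
first group acts by diagonal translation and the second by exchanging
coordinates. It has two orbits, with classes $2-y_1$ and $2-y_{12}$. Hence
\[
P_{C_2}(t)=(4-2y_1)+(by_1-1)y_2,
\]
and $\theta(t)=by-1$. Now $-1=\theta(2)=\theta(t)+\theta(y)$ gives
$\theta(y)=-by$.

Since $y^2+2\theta(y)=2(1-b)y=0$, the product formula gives
$\theta(sy)=-bs^2y$. The sum formula finishes the proof.
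\end{proof}

Let
\[
g(T)=\sum_{k\geq1}(-1)^k\frac{2^{k-1}}kT^k=-\tfrac12\log(1+2T).
\]
This series lies in the $2$-adic completion of $\Z[T]$. Since $\pi_0R$ is
Ext-$2$-complete, each ring map $\Z[T]\to\pi_0R$ extends uniquely to that
completion. So $g$ can be evaluated naturally at any element of $\pi_0R$,
whether or not $\pi_0R$ is separated. This is the meaning of the series in
\eqref{thm-k1}.

\begin{proof}[Proof of \eqref{thm-k1}]
Replacing $R$ by $R^K$, we may assume that $K$ is a point. Put
$a(u)=\theta(u)/u^2$ and $\cL(u)=g(a(u))+\varepsilon\,a(u)^2$. We check the
conditions of \eqref{prop-recognition} with $q=0$. Condition (a) is clear.
For (c), $\theta(\iota)=0$ gives $a(1+\iota)=-\iota$, so
$\cL(1+\iota)=\iota$.

For (b), write $a=a(u)$. We have $u^y=(1+ay)^{-1}=1+sy$, where
$s=-a/(1+2a)$. Thus $g(s)=-g(a)$ and $\varepsilon s^2=\varepsilon a^2$. By
\eqref{lem-theta},
\[
a(u^y)=-\frac{s+bs^2}{(1+2s)^2}\,y=hy+\varepsilon s^2y,
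\qquad\text{where}\quad h=-\frac{s+s^2}{(1+2s)^2}.
\]
We claim that $g(hy)=-y\,g(s)$. It is enough to check this in the torsion
free ring $\Z[s]^\wedge_2[y]/(y^2-2y)$, and so to check it at $y=0$ and
$y=2$. The first case is trivial, and the second follows from
$1+4h=(1+2s)^{-2}$.

Since $\varepsilon^2=2\varepsilon=0$ and $g'\equiv1$ mod $2$, we obtain
\[
g(a(u^y))=g(hy)+\varepsilon s^2y=y\bigl(g(a)+\varepsilon a^2\bigr).
\]
Finally $\varepsilon\,a(u^y)^2=0$, because $\varepsilon y^2=0$. Therefore
$\cL(u^y)=y\,\cL(u)$.
\end{proof}

\section{The logarithm on a suspension}\label{sec-suspension}

\subsection{Vanishing of the higher terms}

By \eqref{lem-euler}(a), a power of $a_{\bar\rho_{V_j}}$ vanishes when
$j>n$. For large $j$ the first power already does.

\begin{lemma}\label{lem-first-power}
There is $J\geq n$ such that $a_{\bar\rho_{V_j}}=0$ for all $j>J$.
\end{lemma}
\begin{proof}
For a subset $I\subseteq\{1,\dots,j\}$ of size $n+1$, let $\sigma_I$ be the
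pullback of $q_0\bar\rho_{V_{n+1}}$ along the corresponding projection
$V_j\to V_{n+1}$. Let $M=\prod_IS(\sigma_I)$. Each $a_{\sigma_I}$ is zero.
So the Gysin sequences show that restriction to $M$ is injective on Borel
$LS$-cohomology, with any twist by a representation. It is therefore enough
to find an equivariant map $M\to S(\bar\rho_{V_j})$.

A subgroup of $V_j$ of rank greater than $n$ surjects onto $V_{n+1}$ under
one of the projections, so it has no fixed point on $M$. Thus every
isotropy group $H$ of $M$ has rank at most $n$, and $S(\bar\rho_{V_j})^H$
is a sphere of dimension at least $p^{j-n}-2$. On the other hand
\[
\dim M\leq q_0\,p^{n+1}\binom j{n+1},
\]
which is less than $p^{j-n}-2$ for large $j$. For such $j$ the map can be
constructed one equivariant cell at a time.
\end{proof}

Let $x\in\widetilde R^0(\Sigma^qK)$ and $V=V_j$. The class $P_V(x)$ is
pulled back along the diagonal
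$\Sigma^qK\to(\Sigma^qK)^{\wedge V}$. On the sphere coordinate this
diagonal is the inclusion $S^q\to S^q\wedge S^{q\bar\rho_V}$. So $P_V(x)$
is a multiple of $a_{q\bar\rho_V}$. For $j>n$, the representation
$\bar\rho_{V_j}$ contains a pullback of $\bar\rho_{V_{n+1}}$. We conclude
that
\begin{equation}\label{eq-vanish}
\alpha_j(x)=0\quad\text{if $j>J$ and $q\geq1$, or if $j>n$ and $q\geq q_0$.}
\end{equation}

\subsection{A transfer formula}

Identify $\pi_1R$ with $\widetilde R^0(S^1)$, and write $t=[C_p]$ and
$P=P_{C_p}$. We use the standard formulas for power operations
\cite{BMMS}. Products of reduced classes on a suspension vanish. Hence $P$
is additive on such classes, and so are its iterates $P_{V_j}$ and the
operations $\alpha_j\colon\pi_1R\to\pi_1R$. For the same reason
\begin{equation}\label{eq-one-plus}
P(1+x)=1+tx+P(x),\qquad x\in\pi_1R.
\end{equation}
In the next lemma $\alpha_j$ is also applied in the ring $R^{BC_p}$, and
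$\alpha_{-1}=0$.

\begin{lemma}\label{lem-transfer}
For $x\in\pi_1R$ and $j\geq0$ we have
\[
\alpha_j(tx)=t\,\alpha_j(x)+(p^j-1)\,\alpha_{j-1}(Px)
\quad\text{in }\pi_1R^{BC_p}.
\]
\end{lemma}
\begin{proof}
Let $V=V_j$. We have $P_V(tx)=P_V(t)P_V(x)$, and $P_V(t)$ is the class of
the $V\times C_p$-set of all functions $V\to C_p$. The stabilizer of such a
function is the graph of a homomorphism $V'\to C_p$, for some subgroup
$V'\subseteq V$. Its orbit contributes the transfer, from this graph, of
\[
P_V(x)|_{V'}=P_{V'}(x)^{[V:V']}.
\]
This is zero unless $V'=V$. The functions with $V'=V$ are the affine ones,
and they form one orbit for each homomorphism $f\colon V\to C_p$. The
composite of the inclusion of the graph of $f$ with the projection to $C_p$
is $f$. So integration over $BV$ gives
\[
\alpha_j(tx)=\sum_{f\colon V\to C_p}(Bf)_!\,P_V(x).
\]
If $f$ is trivial, then $Bf$ factors through a point, and the term is
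$t\,\alpha_j(x)$. If $f$ is nontrivial, choose an isomorphism
$V\cong V_{j-1}\times C_p$ under which $f$ is the projection. Then
$P_V(x)=P_{V_{j-1}}(Px)$, and the term is $\alpha_{j-1}(Px)$.
\end{proof}

\begin{proof}[Proof of \eqref{thm-euler}]
For a based space $K'$, the group $\widetilde R^0(\Sigma K')$ embeds in
$\pi_1R^{K'}$, compatibly with all the operations involved. So it suffices
to prove the formula for $x\in\pi_1R$.

Put $\kappa_j=\prod_{i=1}^j(1-p^i)^{-1}$ and
$\Psi=\sum_{j\geq0}\kappa_j\alpha_j$. By \eqref{eq-vanish} the sum stops at
$j=J$. Define $\cL(1+x)=\Psi(x)$. This is a natural homomorphism
$\pi_1\gl_1R\to\pi_1R$, and it satisfies (a) and (c) of
\eqref{prop-recognition}. Since $(p^j-1)\kappa_j=-\kappa_{j-1}$ for
$j\geq1$, \eqref{lem-transfer} gives
\[
\Psi(tx)=t\,\Psi(x)-\Psi(Px).
\]
By \eqref{eq-one-plus}, this says that $\cL((1+x)^t)=t\,\cL(1+x)$. As $\cL$
is a homomorphism, the same holds with $y=p-t$ in place of $t$. This is
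condition (b), so $\cL=\ell$. The last sentence of the theorem is part of
\eqref{eq-vanish}.
\end{proof}

\end{document}
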